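\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{im}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{notationassumption}[theorem]{Notation and Assumptions}
\newtheorem{introremark}{Remark}

\begin{document}
\title{Diophantine Undecidability of Local Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
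Let $M$ be a finitely generated module over a polynomial ring over $\Q$, and let $I$ be the ideal generated by three of the variables. We prove that no algorithm decides whether $H^2_I(M)$ is zero, finitely generated or Artinian, or whether it has finitely many associated primes. Thus each of Huneke's four problems on local cohomology is undecidable. Every recursively enumerable set of integer points is the support of such a module $H^2_I(M)$, and supports which are not closed occur over every field. A variant of the method answers a question of Poonen: no algorithm decides whether a smooth variety has a nontrivial automorphism.
\end{abstract}
\maketitle

\section{Introduction}

Much of the work on finiteness properties of local cohomology is organized around four problems listed by Huneke in \cite{Hu}. Let $S$ be a Noetherian ring, $I$ an ideal and $M$ a finitely generated module. When is $H^i_I(M)$ zero? When is it finitely generated? When is it Artinian? When does it have finitely many associated primes? If $S$ is finitely generated over $\Q$, the data have a finite description, and one may ask for an algorithm, as Hilbert did for Diophantine equations in his Tenth Problem.

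A great deal is known when $S$ is a polynomial ring over a field and $M=S$. The set of associated primes is then finite, by work of Huneke and Sharp \cite{HS} and of Lyubeznik \cite{Ly1}. Vanishing can be decided, by algorithms of Lyubeznik \cite{Ly2} in positive characteristic and of Walther \cite{Wa} in characteristic 0. These results depend on an action of Frobenius or of differential operators, which a general module $M$ does not have.

In general the set of associated primes can be infinite, as Singh \cite{Si} and Katzman \cite{Ka} showed. Their examples left open the question whether the set of \emph{minimal} primes is always finite, that is, whether the support of $H^i_I(M)$ is always Zariski closed. (See \cite{HKM} and the survey \cite{Ho}.) Huneke, Katz and Marley \cite{HKM} proved that it is closed if $I$ has cohomological dimension at most two, or if $S$ is local of dimension at most four. For hypersurface rings of positive characteristic, see \cite{HNB} and \cite{KZ}.

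We show that Hilbert's Tenth Problem is contained in each of the four problems, and that the support can be as complicated as any Diophantine set.

\begin{introthm}\label{thm:undecidable}
Let $S$ be the polynomial ring over $\Q$ in $101$ variables, and let $I$ be generated by three of them. For each of the following properties, there is no algorithm which takes a finite presentation of an $S$-module $M$ and decides whether $H^2_I(M)$ has the property: being zero; being finitely generated; being Artinian; having finitely many associated primes; having closed support.
\end{introthm}

\begin{introthm}\label{thm:support}
In both statements below, $I$ is generated by three of the variables.
\begin{enumerate}
\item Let $\Sigma\subset\Z^l$ be recursively enumerable. Then there is a finitely generated module $M$ over a polynomial ring over $\Q$ such that the support of $H^2_I(M)$ is exactly the set of closed points $\Sigma\times\{0\}$.
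\item Let $\kappa$ be any field. Then there is a finitely generated module $M$ over the power series ring in $14$ variables over $\kappa$ such that $H^2_I(M)$ has infinitely many minimal primes.
\end{enumerate}
\end{introthm}

\begin{introremark}
The degree $2$ in Theorem \ref{thm:undecidable} is the least for which vanishing is undecidable. Indeed $H^0_I(M)$ is computable, and $H^1_I(M)=0$ if and only if $\Ext^1_S(S/I,M/H^0_I(M))=0$. In degree $3$, undecidability of vanishing and non-closed supports occur even when the module is the ring itself and the ring is a domain (Proposition \ref{prop:domain}).
\end{introremark}

\begin{introremark}
Theorem \ref{thm:support} answers the question on supports in the negative. We cannot exclude that a counterexample has appeared very recently; Theorems \ref{thm:undecidable} and \ref{thm:support}(1) go well beyond the existence of one. We do not settle the case of the top local cohomology module, nor the decision problems in positive characteristic.
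\end{introremark}

The method also applies to a geometric question. Poonen \cite{Po2} proved that one cannot decide whether some automorphism of a variety carries a given point into a given subvariety. He asked whether one can decide if a variety has any nontrivial automorphism \cite[Question 12.1]{Po3}.

\begin{introthm}\label{thm:aut}
There is no algorithm which decides whether a smooth irreducible quasi-projective variety over $\overline{\Q}$ has a nontrivial automorphism. Nor is there one which decides whether its automorphism group is finite.
\end{introthm}

\begin{introremark}
Our proof does not give Theorem \ref{thm:aut} for projective or for affine varieties.
\end{introremark}

The idea comes from the work of Moret-Bailly and Shlapentokh \cite{MBS} on holomorphy rings, which builds on that of Denef \cite{De}. To prove undecidability they do not need to define $\Z$. They take the multiples $[n]P$ of a point of infinite order and recover $n$ only modulo a prime which is not inverted in the ring. We do the same with the powers of units in $B[t]/(t^d)$, starting from the congruence $(1+t)^n\equiv 1+nt \bmod t^2$. Every polynomial in the exponents can be read off \emph{linearly} from such an expansion at the prime $t$, and this makes it accessible to modules. In \cite{MBS} a theorem on ranks of elliptic curves ensures that only integer multiples occur. Here a grading by $\Z^k$ does that job.

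Several other ingredients have precedents. Multigraded section rings were used in \cite{CCHS} to produce irregular behavior of local cohomology. Proposition \ref{prop:domain} uses syzygies in the manner of \cite{EG}. Section \ref{sec:aut} combines Serre's affine bundles without nonconstant functions (see \cite[Chapter VI]{Ha}) with the encoding of Diophantine equations by the operators $z_i\,\partial/\partial z_i$ (see \cite{DL}).

\section{Basic Facts on Diophantine Equations.}

Rings are commutative, and $\N$ contains $0$. We use the following form of the negative solution of Hilbert's Tenth Problem. Part (1) is due to Davis, Putnam, Robinson and Matiyasevich (see \cite{Da}), and part (2) to Sun \cite{Su}. The number $11$ matters only for the count of variables in Theorem \ref{thm:undecidable}.

\begin{theorem}\label{thm:DPRM}\leavevmode
\begin{enumerate}
\item Every recursively enumerable subset of $\Z^l$ is the projection of the set of integer zeros of a polynomial with integer coefficients. No algorithm decides whether such a polynomial has a zero with coordinates in $\N$.
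\item No algorithm decides whether a polynomial in $\Z[X_1,\dots,X_{11}]$ has a zero in $\Z^{11}$.
\end{enumerate}
\end{theorem}

For units $\eps_1,\dots,\eps_k$ of a ring and $n\in\Z^k$, write $\eps^n=\prod_i\eps_i^{n_i}$. The next lemma is our source of integers.

\begin{lemma}\label{le:integers}
Let $B$ be a ring and let $P_1,\dots,P_r\in B[X_1,\dots,X_k]$. Then one can construct an integer $d\geq2$, units $\eps_1,\dots,\eps_k$ of $B[t]/(t^d)$, and surjective $B$-linear maps $\lambda_j:B[t]/(t^d)\to B$ such that
\[
\lambda_j(\eps^n)=P_j(n)\qquad\text{for all } n\in\Z^k \text{ and } 1\leq j\leq r.
\]
\end{lemma}

\begin{proof}
Choose an integer $\delta\geq2$ greater than the total degree of every $P_j$. Put
\[
e_i=\delta^k+\delta^{i-1},\qquad d=\delta^{k+1},\qquad \eps_i=1+t^{e_i}.
\]
For $a\in\N^k$ write $|a|=\sum a_i$ and $e\cdot a=\sum e_ia_i$. If $|a|<\delta$, then $e\cdot a<d$, and the digits of $e\cdot a$ in base $\delta$ are $a_1,\dots,a_k,|a|$. If $|a|\geq\delta$, then $e\cdot a\geq d$. Hence the binomial series gives
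\[
\eps^n\equiv\sum_{|a|<\delta}\binom{n_1}{a_1}\cdots\binom{n_k}{a_k}\,t^{e\cdot a} \pmod{t^d},
\]
where the exponents $e\cdot a$ are distinct and none of them is $1$.

Write $P_j=\sum_{|a|<\delta}b_{j,a}\prod_i\binom{X_i}{a_i}$ as a function on $\Z^k$, with $b_{j,a}\in B$. This is possible because $X^m$ is an integer combination of the $\binom{X}{a}$ with $a\leq m$. Define $\lambda_j(t^{e\cdot a})=b_{j,a}$ and $\lambda_j(t)=1$, and let $\lambda_j$ vanish on the other powers of $t$.
\end{proof}

The following fact is well known (compare \cite{Va}). It is needed only in Section \ref{sec:aut}.

\begin{lemma}\label{le:det}
Given $P\in\Z[X_1,\dots,X_k]$, one can construct square integer matrices $A_0,\dots,A_k$ with $P=\det(A_0+\sum_iX_iA_i)$.
\end{lemma}

\begin{proof}
Start with the matrix $(P)$. Suppose that the entry in position $(\alpha,\beta)$ has a term $X_ic$ of degree at least two. Delete this term and add a last row and column. Give them the entry $X_i$ in row $\alpha$, the entry $-c$ in column $\beta$, the entry $1$ in the corner, and zeros elsewhere. The determinant is unchanged. After finitely many steps all entries have degree at most one.
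\end{proof}

\section{Basic Facts on Local Cohomology.}

We refer to \cite{BS} for the following facts, which hold for arbitrary modules over Noetherian rings. The functor $H^i_I$ depends only on the radical of $I$. It commutes with direct sums, flat base change and restriction of scalars. If $T$ is $I$-torsion, then $H^0_I(T)=T$ and $H^i_I(T)=0$ for $i>0$. If $I$ is generated by $c$ variables of a polynomial ring, then $H^i_I$ vanishes on free modules for $i\neq c$.

\begin{lemma}\label{le:segre}
Let $B$ be Noetherian and let $s\in B[t]$ be monic of degree $d\geq1$. Let $\Lambda\subset B[t,v_0,v_1]$ be the graded ring whose part of degree $m$ consists of the polynomials which are homogeneous of degree $m$ in $v_0,v_1$ and have degree at most $dm$ in $t$.
\begin{enumerate}
\item As a module over $B[v_0,v_1,sv_0,sv_1]$, the ring $\Lambda$ is generated by $1$ and the elements $t^jv_l$ with $0\leq j\leq d$ and $l=0,1$.
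\item If $J=(v_0,\,sv_1,\,v_1+sv_0)\subset\Lambda$, then $H^i_J(\Lambda)=0$ for $i\leq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m\geq1$, a polynomial in $t$ of degree at most $dm$ can be written as $\sum_{a=0}^{m-1}c_as^a$ with $\deg c_a\leq d$. This gives (1).

For (2), observe that $\Lambda=\bigoplus_{m\in\Z}H^0(\PP^1_B\times\PP^1_B,\calO(dm,m))$. As $s$ is monic, the sections $1$ and $s$ of $\calO(d)$ have no common zero. The generators of $J$ are the coefficients of $(1+sT)(v_0+v_1T)$ as a polynomial in $T$, so they have no common zero on $\PP^1_B\times\PP^1_B$. Thus $J$ has the same radical as the irrelevant ideal. It follows that $H^0_J(\Lambda)=H^1_J(\Lambda)=0$ and
\[
H^2_J(\Lambda)=\bigoplus_{m\in\Z}H^1(\PP^1_B\times\PP^1_B,\calO(dm,m)).
\]
Each summand vanishes by the K\"unneth formula, because $dm$ and $m$ have the same sign.
\end{proof}

Theorems \ref{thm:undecidable} and \ref{thm:support} are consequences of one statement, which is proved in Section \ref{sec:main}.

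\begin{theorem}\label{thm:main}
Let $B$ be a Noetherian ring and let $s\in B[t]$ be monic of positive degree. Let $\eps_1,\dots,\eps_k$ be units of $B[t]/(s)$, and let $\lambda_1,\dots,\lambda_r:B[t]/(s)\to B$ be $B$-linear maps, with $\lambda_1$ surjective. Let $S$ be the polynomial ring over $B$ in $8k+4$ variables, and let $I$ be generated by the first three. Then there is a finitely generated graded $S$-module $M$ such that
\[
H^2_I(M)\cong\bigoplus_{n\in\Z^k}B/\bigl(\lambda_1(\eps^n),\dots,\lambda_r(\eps^n)\bigr),
\]
where the variables of $S$ act as zero on the right-hand side. If $B$ is a polynomial ring over $\Q$, a presentation of $M$ can be computed from the data.
\end{theorem}

\noindent\emph{Proof of Theorems \ref{thm:undecidable} and \ref{thm:support}} (from \ref{thm:main}): By Lemma \ref{le:integers}, for any $P_1,\dots,P_r$ in $B[X_1,\dots,X_k]$ we obtain a module $M$ with
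\begin{equation}\label{eq:sum}
H^2_I(M)\cong\bigoplus_{n\in\Z^k}B/\bigl(P_1(n),\dots,P_r(n)\bigr).
\end{equation}

Given $P\in\Z[X_1,\dots,X_{11}]$, take $B=\Q[c]$, $k=12$, $P_1=P$ and $P_2=c-X_{12}$. Then $S$ has $101$ variables over $\Q$. If $P$ has no integer zero, the module (\ref{eq:sum}) is zero and has all five properties in Theorem \ref{thm:undecidable}. Otherwise it is a direct sum of modules $\Q[c]/(c-m)$ in which every $m\in\Z$ occurs, and it has none of them. Theorem \ref{thm:undecidable} now follows from Theorem \ref{thm:DPRM}(2).

For Theorem \ref{thm:support}(1), write $\Sigma$ as the projection to the first $l$ coordinates of the set of integer zeros of $P\in\Z[X_1,\dots,X_k]$. Apply (\ref{eq:sum}) with $B=\Q[c_1,\dots,c_l]$ and the polynomials $P,c_1-X_1,\dots,c_l-X_l$. The nonzero summands are the residue fields of the points of $\Sigma$, and each of these occurs.

For Theorem \ref{thm:support}(2), take $B=\kappa[a,a^{-1},c]$, $s=t(t-1)$ and $k=r=1$. Identify $B[t]/(s)$ with $B\times B$, and put $\eps_1=(a,1)$ and $\lambda_1(b,b')=b-cb'$. Theorem \ref{thm:main} gives
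\[
H^2_I(M)\cong\bigoplus_{n\in\Z}B/(a^n-c).
\]
Complete $S$ at the maximal ideal generated by $a-1$, $c-1$ and its $12$ variables. By flat base change, the local cohomology becomes $\bigoplus_n\kappa[[a-1,c-1]]/(a^n-c)$. The ideals $(a^n-c)$ are distinct primes of height one in $\kappa[[a-1,c-1]]$, so each is minimal in the support.\qed

\medskip
We record how to pass from modules to domains.

\begin{proposition}\label{prop:domain}
In Theorem \ref{thm:main}, assume that $B$ is a domain. Put $S'=S[w]$ and $I'=(I,w)$. Then there is a domain $R$, containing $S'$ and finite over it, with $H^3_{I'}(R)\cong H^2_I(M)$ as $S'$-modules, where $w$ acts as zero on $M$. If the support of $H^2_I(M)$ is not closed, then neither is the support of $H^3_{I'}(R)$ in $\Spec R$.
\end{proposition}

\begin{proof}
Choose an exact sequence $0\to L\to F\to M\to0$ with $F$ free of rank $\rho\geq1$ over $S'$. Then $wF\subset L$, and $H^3_{I'}(L)\cong H^2_{I'}(M)=H^2_I(M)$. Embed $S'$ in the polynomial ring $S[\theta]$ by $w=\theta^{\rho+1}$, and identify $F$ with $\bigoplus_{i=1}^{\rho}S'\theta^i$. Put $R=S'\oplus wL$. This is a subring of $S[\theta]$, since $(wL)^2\subset w^2S[\theta]\subset R$. As a module it is isomorphic to $S'\oplus L$, and $H^3_{I'}(S')=0$. Finally, the finite morphism $\Spec R\to\Spec S'$ is closed and maps the support over $R$ onto the support over $S'$.
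\end{proof}

\section{Local Cohomology Modules with Prescribed Summands.}\label{sec:main}

We first realize the required direct sum as the local cohomology of a large module. We then show that this module is finitely generated up to $I$-torsion.

\begin{notationassumption}\label{not:1}
We keep the data of Theorem \ref{thm:main} and add the following.
\begin{itemize}
\item Let $d=\deg s$, and let $\Lambda$ be the ring of Lemma \ref{le:segre}.
\item Let $Q=\bigoplus_{n\in\Z^k}B/(\lambda_1(\eps^n),\dots,\lambda_r(\eps^n))$.
\item Let $u_1,\dots,u_k$ be variables of degree $0$. Define graded rings
\[
G=\Lambda[u_1^{\pm1},\dots,u_k^{\pm1}],\qquad T=B[v_0,v_1][u_1^{\pm1},\dots,u_k^{\pm1}].
\]
\item Let $\eta_i^{+},\eta_i^{-}\in B[t]$ be the representatives of degree less than $d$ of $\eps_i^{-1}$ and $\eps_i$, respectively.
\item Define graded $B$-algebra homomorphisms $S\to G$ and $S\to T$ by giving the images of the variables:
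\[
\begin{array}{c|cccccc}
\text{in } G & v_0 & sv_1 & v_1+sv_0 & v_1 & s\,u_i^{\pm1}v_l & \eta_i^{\pm}u_i^{\pm1}v_l\\[1mm] \hline
\rule{0mm}{5mm}\text{in } T & v_0 & 0 & v_1 & v_1 & 0 & u_i^{\pm1}v_l
\end{array}
\]
Here $1\leq i\leq k$ and $l=0,1$, so each of the last two columns accounts for $4k$ variables. The first three columns correspond to the generators of $I$.
\item Let $\Phi:G^r\to T$ be the $B$-linear map given on the $j$-th summand by
\[
g(t)\,u^n\mu\longmapsto\lambda_j(g\,\eps^n)\,u^n\mu,
\]
where $n\in\Z^k$, $\mu$ is a monomial in $v_0,v_1$, and $\deg g\leq d\deg\mu$.
\end{itemize}
\end{notationassumption}

\begin{lemma}\label{le:coker}
The map $\Phi$ is a homomorphism of graded $S$-modules. Its cokernel is $Q$, placed in degree $0$.
\end{lemma}

\begin{proof}
The map $\Phi$ commutes with $v_0$ and $v_1$ and kills all multiples of $s$. This proves linearity for the variables in the first five columns. For the last column, multiplication by $\eta_i^{\pm}u_i^{\pm1}$ replaces $g$ by $\eta_i^{\pm}g$ and $\eps^n$ by $\eps_i^{\pm1}\eps^n$. It therefore leaves $g\eps^n\in B[t]/(s)$ unchanged, as required.

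In degree $m\geq1$, the polynomial $g$ runs through all classes modulo $s$, and hence so does $g\eps^n$. Since $\lambda_1$ is surjective, $\Phi$ is surjective in these degrees. In degree $0$ we have $g\in B$, and the image is $\bigoplus_n(\lambda_1(\eps^n),\dots,\lambda_r(\eps^n))u^n$.
\end{proof}

\begin{lemma}\label{le:ker}
We have $H^2_I(\ker\Phi)\cong Q$.
\end{lemma}

\begin{proof}
The ring $G$ is free over $\Lambda$, so $H^1_I(G^r)=H^2_I(G^r)=0$ by Lemma \ref{le:segre}(2). Hence $H^2_I(\ker\Phi)\cong H^1_I(\im\Phi)$. Next, $IT=(v_0,v_1)T$, so $H^0_I(T)=H^1_I(T)=0$. Hence $H^1_I(\im\Phi)\cong H^0_I(Q)$. Since $Q$ is concentrated in degree $0$, it is killed by all the variables of $S$, and $H^0_I(Q)=Q$.
\end{proof}

\begin{lemma}\label{le:finite}
Let $N$ be the $S$-submodule of $G$ generated by $1$ and the elements $t^jv_l$ with $0\leq j\leq d$ and $l=0,1$. Then $G/N$ is $I$-torsion.
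\end{lemma}

\begin{proof}
The image of $S$ in $G$ contains $v_0,v_1,sv_0,sv_1$. By Lemma \ref{le:segre}(1), $N$ is therefore the subring of $G$ generated by $\Lambda$ and this image. The ideal $IN$ is contained in $(v_0,v_1,sv_0,sv_1)N$. So it is enough to prove $N_h=G_h$ when $h$ is one of these four elements, that is, to prove $u_i^{\pm1}\in N_h$.

If $h=sv_l$, then $u_i^{\pm1}=(s\,u_i^{\pm1}v_l)/h$. If $h=v_l$, then $N_h$ contains $t$, $s\,u_i^{\pm1}$ and $\eta_i^{\pm}u_i^{\pm1}$. Since $\eta_i^{\pm}$ is a unit modulo $s$, there are $\alpha,\beta\in B[t]$ with $\alpha s+\beta\eta_i^{\pm}=1$. Multiplying by $u_i^{\pm1}$ gives $u_i^{\pm1}\in N_h$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:main}:} Put $M=N^r\cap\ker\Phi$. It is a graded submodule of $N^r$, and so is finitely generated. The quotient $(\ker\Phi)/M$ embeds in $(G/N)^r$, which is $I$-torsion by Lemma \ref{le:finite}. Thus $H^1_I$ and $H^2_I$ vanish on this quotient, and Lemma \ref{le:ker} gives
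\[
H^2_I(M)\cong H^2_I(\ker\Phi)\cong Q.
\]

Suppose that $B$ is a polynomial ring over $\Q$. Let $F\to N^r$ be the surjection from a free module given by the generators in Lemma \ref{le:finite}. Then $M=\ker(F\to T)/\ker(F\to G^r)$. Both kernels are modules of $S$-linear relations among finitely many explicit Laurent polynomials, or vectors of them. They can be computed by elimination with Gr\"obner bases, and this yields a presentation of $M$.\qed

\section{Diophantine Undecidability of Automorphism Groups.}\label{sec:aut}

In this section we work over $\kappa=\overline{\Q}$. The integers will again be read off at primes, this time as residues on a smooth curve.

We use the following theorem of Poonen \cite{Po1}. For $n\geq1$ and $d\geq3$ with $(n,d)\neq(1,3),(2,4)$, there is an explicit smooth hypersurface of degree $d$ in $\PP^{n+1}$ with no nontrivial automorphism over $\kappa$.

\begin{notationassumption}\label{not:2}
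The notation below is independent of that of Section \ref{sec:main}.
\begin{itemize}
\item Let $P\in\Z[X_1,\dots,X_k]$ be nonzero. Let $C$ be a smooth plane curve of genus $g\geq\max(k,3)$ with $\Aut(C)=1$, and let $K=\kappa(C)$.
\item Regard $P$ as a polynomial in $g$ variables. By Lemma \ref{le:det}, write $P=\det(A_0+\sum_{i=1}^gX_iA_i)$ with matrices of size $r$.
\item Let $D=p_1+\dots+p_g$ and $D'$ be disjoint reduced effective divisors of degree $g$, each with $h^0=1$ and $h^1=0$. (General divisors have these properties.) Let $q$ be a point outside $D$ and $D'$, and let $t_i\in K$ have order one at $p_i$.
\item Let $\calA$ be the sheaf of subrings of $K[z_1,\dots,z_g]$ with the following stalks. At $p\notin D$ the stalk is $\calO_{C,p}[z_1,\dots,z_g]$. At $p_i$ it is $\calO_{C,p_i}[w_1,\dots,w_g]$, where $w_i=z_i-1/t_i$ and $w_j=z_j$ for $j\neq i$.
\item Let $U=\Spec_C\calA$, a bundle of affine spaces over $C$. Its fiber $U_p$ has coordinates $z$ if $p\notin D$, and $w$ if $p\in D$. Divisors on $C$ are pulled back to $U$ without change of notation.
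\item Let $\calA_m\subset\calA$ consist of the polynomials of degree at most $m$. For $f\in K[z]$, let $f_m$ be its homogeneous part of degree $m$, and let $\partial_if=\partial f/\partial z_i$.
\end{itemize}
\end{notationassumption}

\begin{lemma}\label{le:residue}\leavevmode
\begin{enumerate}
\item For $\Delta=D$ or $D'$, the map $f\mapsto f_m$ identifies $H^0(\calA_m(\Delta))/H^0(\calA_{m-1}(\Delta))$ with the space $\kappa[z]_m$ of forms of degree $m$.
\item If $f\in H^0(\calA_m(D))$, the restriction of $t_if$ to $U_{p_i}$ is $(\partial_if_m)(w)$ plus terms of degree less than $m-1$.
\item $H^0(U,\calO_U)=\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\calA_m/\calA_{m-1}=\calO_C\otimes\kappa[z]_m$. By induction $H^1(\calA_m(\Delta))=0$, and (1) follows from $H^0(\calO_C(\Delta))=\kappa$.

In (2), the form $f_m$ has constant coefficients by (1). In the coordinates at $p_i$,
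\[
f=f_m(w)+\bigl(f_{m-1}(w)+t_i^{-1}(\partial_if_m)(w)\bigr)+\text{terms of lower degree},
\]
and all coefficients have at most a simple pole at $p_i$. This holds for each $i$, so the coefficients of $f_{m-1}$ lie in $H^0(\calO_C(D))=\kappa$. Now multiply by $t_i$ and reduce modulo $p_i$.

If $f\in H^0(\calA)$ has degree $m$, then $t_if$ vanishes on $U_{p_i}$. By (2), $\partial_if_m=0$ for all $i$, and so $m=0$.
\end{proof}

\begin{lemma}\label{le:bundle}
One can construct a vector bundle $\calV$ on $U$ and a nonzero class in $H^1(U,\calV)$ such that $H^0(U,\calV)\neq0$ if and only if $P$ has a zero in $\N^g$.
\end{lemma}

\begin{proof}
Consider the homomorphism of $\calO_U$-modules
\[
\Psi:\calO_U(D)^r\oplus\bigl(\calO_U(D')^r\bigr)^g\longrightarrow\calO_{U_q}^r\oplus\bigoplus_{i=1}^g\calO_{U_{p_i}}^r
\]
which sends $(f,h_1,\dots,h_g)$ to the restrictions
\[
\Bigl(A_0f+\sum_iA_ih_i\Bigr)\Big|_{U_q}\qquad\text{and}\qquad (h_i-w_it_if)\big|_{U_{p_i}}\quad(1\leq i\leq g).
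\]
Since $P\neq0$, the block matrix $(A_0,\dots,A_g)$ has rank $r$. So $\Psi$ is a surjection of sheaves onto a vector bundle on a smooth divisor, and its kernel $\calV_0$ is locally free.

By Lemma \ref{le:residue}, the map induced by $\Psi$ on global sections respects the filtrations by degree. The graded pieces of degree $m$ of its source and target are both $\kappa[z]_m^{r(g+1)}$, and the map between them is
\[
(f,h_1,\dots,h_g)\longmapsto\Bigl(A_0f+\sum_iA_ih_i,\ h_1-z_1\partial_1f,\ \dots,\ h_g-z_g\partial_gf\Bigr).
\]
As $z_i\partial_iz^n=n_iz^n$, this map has one block for each monomial $z^n$, of determinant
\[
\det\Bigl(A_0+\sum_in_iA_i\Bigr)=P(n).
\]
On sections of degree at most $m$, the map $\Psi$ is therefore given by a square block triangular matrix of determinant $\prod_{|n|\leq m}P(n)$. Every section has finite degree, so $H^0(U,\calV_0)\neq0$ exactly when $P$ has a zero in $\N^g$.

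Put $\calV=\calV_0\oplus\calO_U(-q)$. By Lemma \ref{le:residue}(3), the second summand has no nonzero section, and the function $z_1$ on $U_q$ does not extend to $U$. Its image under the connecting map is a nonzero class in $H^1(U,\calO_U(-q))$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:aut}:} We construct a smooth irreducible quasi-projective variety $X$ with $\Aut(X)\cong H^0(U,\calV)$. This vector space is either zero or infinite, so the theorem will follow from Lemma \ref{le:bundle} and Theorem \ref{thm:DPRM}(1).

Let $Z$ be the bundle of one-dimensional quotients of $\calV$. Then $H^i(Z,\calO(1))=H^i(U,\calV)$, and $Z$ is birational to $C\times\PP^e$ for some $e\geq3$. Choose a smooth hypersurface $W\subset\PP^{e+2}$ of degree $e+4$ with $\Aut(W)=1$.

The product $C\times W$ has ample canonical bundle. Hence it is not uniruled, and its birational self-maps are automorphisms. Since $H^0(W,\Omega^1_W)=0$, every morphism $W\to C$ is constant. An automorphism of $C\times W$ therefore induces an automorphism of $C$, which is trivial, and then acts on each fiber $W$, again trivially. So $C\times W$ has no nontrivial birational self-map.

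Projection from a general line gives a dominant rational map $W\dashrightarrow\PP^e$ whose general fiber is a smooth plane curve. We obtain a dominant rational map $C\times W\dashrightarrow Z$ with geometrically irreducible generic fiber. Let $Y$ be a projective resolution of the closure of its graph in $C\times W\times Z$. Then $Y$ is birational to $C\times W$, the morphism $\pi:Y\to Z$ is projective, and $\pi_*\calO_Y=\calO_Z$ because $Z$ is normal. With $\calL=\pi^*\calO(1)$, the projection formula and the Leray spectral sequence give
\[
H^0(Y,\calO_Y)=\kappa,\qquad H^0(Y,\calL)=H^0(U,\calV),\qquad H^1(U,\calV)\hookrightarrow H^1(Y,\calL).
\]
Let $X\to Y$ be the torsor under $\calL$ defined by the class in Lemma \ref{le:bundle}. It is a bundle of affine lines with no section, and $X$ is smooth, irreducible and quasi-projective.

Let $\varphi\in\Aut(X)$. Since $Y$ is not uniruled, $\varphi$ and $\varphi^{-1}$ map general fibers of $X\to Y$ into fibers. So $\varphi$ induces a birational self-map of $Y$, which must be the identity. Hence $\varphi$ is an automorphism over $Y$, given locally by $\xi\mapsto a\xi+b$. The coefficient $a$ does not depend on the trivialization, so $a\in H^0(Y,\calO_Y)=\kappa$. If $a\neq1$, the fixed points $b/(1-a)$ form a section of $X\to Y$, which is impossible. Thus $\varphi$ is translation by a section of $\calL$. Conversely, every such translation is an automorphism, so $\Aut(X)\cong H^0(U,\calV)$.

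It remains to note that $X$ can be computed from $P$. The varieties $C$ and $W$ are explicit. The divisors $D,D'$ and the center of projection are subject to nonempty open conditions which can be tested, so they can be found by search. The other steps are kernels, projective bundles, closures of graphs, gluing along an explicit cocycle, and resolution of singularities, which is constructive in characteristic 0 \cite{BM}.\qed

\begin{thebibliography}{99}

\bibitem{BM} E. Bierstone and P. D. Milman, Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant, \emph{Invent. Math.} 128 (1997).

\bibitem{BS} M. P. Brodmann and R. Y. Sharp, \emph{Local Cohomology}, second edition, Cambridge University Press, 2013.

\bibitem{CCHS} M. Chardin, S. D. Cutkosky, J. Herzog and H. Srinivasan, Duality and tameness, \emph{Michigan Math. J.} 57 (2008).

\bibitem{Da} M. Davis, Hilbert's tenth problem is unsolvable, \emph{Amer. Math. Monthly} 80 (1973).

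\bibitem{De} J. Denef, The Diophantine problem for polynomial rings and fields of rational functions, \emph{Trans. Amer. Math. Soc.} 242 (1978).

\bibitem{DL} J. Denef and L. Lipshitz, Power series solutions of algebraic differential equations, \emph{Math. Ann.} 267 (1984).

\bibitem{EG} E. G. Evans and P. Griffith, Local cohomology modules for normal domains, \emph{J. London Math. Soc.} (2) 19 (1979).

\bibitem{Ha} R. Hartshorne, \emph{Ample Subvarieties of Algebraic Varieties}, Lecture Notes in Math. 156, Springer, 1970.

\bibitem{Ho} M. Hochster, Finiteness properties and numerical behavior of local cohomology, \emph{Comm. Algebra} 47 (2019).

\bibitem{HNB} M. Hochster and L. N\'u\~nez-Betancourt, Support of local cohomology modules over hypersurfaces and rings with FFRT, \emph{Math. Res. Lett.} 24 (2017).

\bibitem{Hu} C. Huneke, Problems on local cohomology, in \emph{Free Resolutions in Commutative Algebra and Algebraic Geometry (Sundance, 1990)}, Jones and Bartlett, 1992.

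\bibitem{HKM} C. Huneke, D. Katz and T. Marley, On the support of local cohomology, \emph{J. Algebra} 322 (2009).

\bibitem{HS} C. Huneke and R. Y. Sharp, Bass numbers of local cohomology modules, \emph{Trans. Amer. Math. Soc.} 339 (1993).

\bibitem{Ka} M. Katzman, An example of an infinite set of associated primes of a local cohomology module, \emph{J. Algebra} 252 (2002).

\bibitem{KZ} M. Katzman and W. Zhang, The support of local cohomology modules, \emph{Int. Math. Res. Not.} (2018).

\bibitem{Ly1} G. Lyubeznik, Finiteness properties of local cohomology modules (an application of $D$-modules to commutative algebra), \emph{Invent. Math.} 113 (1993).

\bibitem{Ly2} G. Lyubeznik, $F$-modules: applications to local cohomology and $D$-modules in characteristic $p>0$, \emph{J. Reine Angew. Math.} 491 (1997).

\bibitem{MBS} L. Moret-Bailly and A. Shlapentokh, Diophantine undecidability of holomorphy rings of function fields of characteristic 0, \emph{Ann. Inst. Fourier} 59 (2009).

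\bibitem{Po1} B. Poonen, Varieties without extra automorphisms III: hypersurfaces, \emph{Finite Fields Appl.} 11 (2005).

\bibitem{Po2} B. Poonen, Automorphisms mapping a point into a subvariety, with an appendix by M. Aschenbrenner, \emph{J. Algebraic Geom.} 20 (2011); arXiv:0902.3571.

\bibitem{Po3} B. Poonen, Undecidable problems: a sampler, in \emph{Interpreting G\"odel}, Cambridge University Press, 2014; arXiv:1204.0299.

\bibitem{Si} A. K. Singh, $p$-torsion elements in local cohomology modules, \emph{Math. Res. Lett.} 7 (2000).

\bibitem{Su} Z.-W. Sun, Further results on Hilbert's Tenth Problem, \emph{Sci. China Math.} 64 (2021).

\bibitem{Va} L. G. Valiant, Completeness classes in algebra, in \emph{Proceedings of the 11th ACM Symposium on Theory of Computing}, 1979.

\bibitem{Wa} U. Walther, Algorithmic computation of local cohomology modules and the local cohomological dimension of algebraic varieties, \emph{J. Pure Appl. Algebra} 139 (1999).

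\end{thebibliography}
\end{document}
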